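\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ps}{p^{\star}}
\newcommand{\pb}{\bar p}
\newcommand{\eps}{\epsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bt}{\mathbf{e}^{\circ}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cl}{C_{\mathrm{list}}}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\dev}{dev}

\begin{document}
\title{Linear-Time Codes Achieving the Capacity of\\ Online (Causal) $q$-ary Error-Erasure Channels}
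\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
An online (or causal) adversary reads a $q$-ary codeword of length $n$ from left to right and corrupts it as he goes, making at most $pn$ errors and $\ps n$ erasures. His time and memory are unlimited. Chen, Jaggi and Langberg determined the capacity of this channel using a random codebook of exponential size, exhaustive decoding, and a linear number of private random bits at the encoder.

We achieve this capacity, for all $q$, $p$ and $\ps$, with explicit codes that are encoded and decoded in time $O(n)$. With $r$ private random bits the error probability is $2^{-\Omega(r)}$, for every $r$ between a constant and $n$. We also prove that near capacity every code has average error probability $\Omega(2^{-r})$. In particular, deterministic codes do not achieve capacity, which answers a question of Dey, Jaggi, Langberg and Sarwate. A variant of the construction is list decodable in near-linear time up to the capacity of the corresponding random-noise channel.
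\end{abstract}

\section{Introduction}

For channels with random noise, the capacity is known and is achieved by codes with fast algorithms. For worst-case noise over a small alphabet, even the capacity is unknown. Causal adversaries lie between the two. A sender (Alice) encodes a message as a word $(x_1,\dots,x_n)$ over an alphabet of size $q$. A jammer (Calvin) may change $pn$ of the symbols and erase $\ps n$ of them, but he must decide the fate of $x_i$ before he sees $x_{i+1}$. A receiver (Bob) must recover the message. Alice may toss private coins. She shares no secret with Bob and receives no feedback.

Write $\theta=1-1/q$ and let $H_q$ be the $q$-ary entropy function. Chen, Jaggi and Langberg \cite[Theorem 1.1]{CJL16} showed that for $2p+\ps<\theta$ the capacity is
\begin{equation}\label{eq:C}
C=\min_{\pb\in[0,p]}\alpha(\pb)\left(1-H_q\left(\frac{\pb}{\alpha(\pb)}\right)\right),
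\qquad \alpha(\pb)=1-\frac{2(p-\pb)+\ps}{\theta}.
\end{equation}
This is the whole range in which the capacity is positive. Their theorem asserts that good codes exist. It leaves open whether such codes can be constructed and decoded efficiently, and whether Alice's coins are needed. We settle both questions.

\subsection{Our Results}

Throughout, $q\ge2$ is any integer and $p,\ps\ge0$. Constants may depend on $q,p,\ps$ and on the gap $\eps$ to capacity, but not on $n$ or $r$.

\begin{theorem}\label{thm:main}
Let $2p+\ps<\theta$ and $0<\eps<C$. There are constants $\kappa>0$ and $r_0$ such that, for all sufficiently large $n$ and every $r$ with $r_0\le r\le n$, there is a code of length $n$ and rate at least $C-\eps$ with the following properties.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item The code is constructed deterministically in polynomial time.
\item The encoder uses at most $r$ random bits, the decoder is deterministic, and both run in time $O(n)$.
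\item For every message and every causal adversary, the error probability is at most $2^{-\kappa r}$. This holds even if Calvin knows the message and sees $\kappa n$ symbols ahead.
\end{enumerate}
\end{theorem}

The rate and the order of the running time are optimal. The next theorem shows that the error probability is also optimal, up to the constant in the exponent.

\begin{theorem}\label{thm:converse}
Let $0<2p+\ps<\theta$. There are constants $\eps_0,\kappa_0>0$ such that the following holds for all sufficiently large $n$ and all $r\ge0$. For every code of length $n$ and rate at least $C-\eps_0$ whose encoder uses $r$ random bits, some causal adversary who is not told the message forces average error probability at least $\kappa_0\max\{2^{-r},q^{-n}\}$.
\end{theorem}

Thus $r(n)$ random bits suffice to achieve capacity if and only if $r(n)\to\infty$. The case $r=0$ says that the capacity of deterministic codes is strictly less than $C$, even under the average error criterion.

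If Bob may output a short list, our construction reaches the capacity of the memoryless channel with error probability $p$ and erasure probability $\ps$. No higher rate is possible, since Calvin can imitate any slightly less noisy memoryless channel.

\begin{theorem}\label{thm:list}
Let $p<\theta(1-\ps)$, let $\Cl=(1-\ps)\bigl(1-H_q(\frac{p}{1-\ps})\bigr)$, and let $0<\eps<\Cl$. There are constants $\kappa>0$ and $r_0$ such that, for infinitely many $n$ and every $r_0\le r\le n$, there is an explicit code of length $n$ and rate at least $\Cl-\eps$ that uses at most $r$ random bits and is encoded and decoded in near-linear time. The decoder outputs $O(1)$ messages. For every message and every causal adversary, they include the transmitted one with probability at least $1-2^{-\kappa r}$.
\end{theorem}

Two matters remain open. First, the constants in our running times grow faster than exponentially in $1/\eps$, so we do not obtain complexity polynomial in the gap to capacity. Second, we do not determine the exact capacity of deterministic codes.

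\subsection{Previous Work}

Upper bounds for binary causal channels were proved in \cite{LJD,DJLS13,BS}. Chen, Jaggi and Langberg matched them in \cite{CJL15} and obtained \eqref{eq:C} in \cite{CJL16}. Zhang, Jaggi, Langberg and Sarwate \cite{ZJLS} extended the characterization to a class of state-deterministic arbitrarily varying channels. All these achievability proofs use random codebooks of exponential size.

The closest result to Theorem~\ref{thm:main} is due to Li, Krishnan, Jaggi, Langberg and Sarwate \cite{LKJLS}. They achieve capacity in polynomial time for binary causal \emph{erasures}, the case $q=2$, $p=0$. Over alphabets that grow with $n$, Reed--Solomon codes are optimal \cite{DJL}. For a fixed alphabet and $p>0$, we know of no earlier capacity-achieving code with a polynomial-time decoder.

Efficient codes of optimal rate for bit flips are known under additional assumptions. If the online channel has small memory, list decoding at rate $1-H_2(p)$ was achieved by Guruswami and Smith \cite{GS} and by Kopparty, Shaltiel and Silbak \cite{KSS}, and unique decoding for $p<1/4$ by Shaltiel and Silbak \cite{SS}. The last two works allow memory $n^{\Omega(1)}$. Joshi, McMorrow, Zhang, Budkuley and Jaggi \cite{JMZBJ} list decode at rate $1-H_q(p)$ in polynomial time when Bob has a low-rate feedback link to Alice. Theorem~\ref{thm:list} needs neither a memory bound nor feedback. Against an adversary who sees the whole codeword, efficient binary list decoding at capacity is a well-known open problem, and our results do not resolve it.

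Dey, Jaggi, Langberg and Sarwate \cite{DJLS16} proved that private randomness is necessary against an erasing adversary who is \emph{delayed} by one bit. They asked whether the same is true without delay. Theorem~\ref{thm:converse} shows that it is, for every alphabet and every mixture of errors and erasures.

\subsection{Proof Technique}

\subsubsection{Converse}

We build on the wait-and-push and babble-and-push attacks of \cite{LJD,DJLS13,BS}. Consider a deterministic code and a time late enough that Calvin's full budget exceeds the Plotkin distance of the remaining suffix. If many messages still share Alice's prefix, wait-and-push succeeds. Otherwise Calvin guesses the rest of the codeword with constant probability, and from then on he acts as an omniscient adversary.

An omniscient adversary can exploit bounds stronger than Plotkin's. By destroying a window of $O(\xi n)$ symbols, Calvin leaves Bob with $q^{\Omega(\xi n)}$ plausible messages. By the linear programming bound, the remaining suffix can protect only $q^{O(\xi^2\log(1/\xi))n}$ of them. For small $\xi$ this gives a strict loss in rate. When the optimal attack has no push phase, we use the Elias--Bassalygo bound instead.

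\subsubsection{Achievability}

The usual route to efficiency is concatenation \cite{For}, with short inner blocks decoded by brute force. It loses rate against an adversary, who can ruin some blocks and leave the others clean. Our idea is to \emph{form the blocks gradually, after the noise has been placed}. Alice transmits in $T=O(1)$ chunks. In each chunk she sends a short hash of every current group of message symbols. She then merges the groups at random, $D$ at a time, along the edges of an expander. Calvin has already committed to his corruptions, so almost every merged group inherits the average noise level of every earlier chunk. The final groups still have constant size.

Bob does not know how the groups were merged. Each final group has only $O(1)$ possible histories, which he can enumerate, but Calvin can plant a convincing false history for every one of them. The true histories have the further property that together they use each part of the received word exactly once. Bob therefore looks for a fractional combination of plausible histories that covers the received word evenly. A constant number of greedy passes finds one. We prove that every such cover, for a suitably chosen guess of the noise levels, is correct on almost all message symbols. An outer code removes the remaining errors.

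Several ingredients come from earlier work. Fresh secrets in each chunk, list decoding a prefix and disambiguating with the suffix, and preferring the earliest decoding point are from \cite{CJL15,CJL16}. Routing symbols along an expander is from \cite{AEL,GI}. Random permutations are used to even out noise in \cite{GS}. In \cite{JMZBJ} this is done stage by stage with the help of feedback, and the decoder there also enumerates quantized noise levels. The greedy procedure is Blackwell's approachability argument \cite{Bla}.

\subsection{Structure}

Section~\ref{sec:model} defines the channel, the encoder and the decoder. Section~\ref{sec:analysis} outlines the analysis. Appendices~\ref{app:converse}, \ref{app:ach} and \ref{app:list} prove Theorems~\ref{thm:converse}, \ref{thm:main} and \ref{thm:list}, respectively. Appendix~\ref{app:special} discusses special cases.

\section{Model}\label{sec:model}

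\paragraph{Channel model:}
Let $\cX=\ZZ_q$ and $\cY=\cX\cup\{\Lambda\}$, where $\Lambda$ marks an erasure. An encoder maps a message in $\cU$ and $r$ uniform bits to a word in $\cX^n$. Its rate is $\frac1n\log_q|\cU|$. A causal adversary knows the code and computes $y_i\in\cY$ from $x_1,\dots,x_i$ and his own coins. On every input he makes at most $pn$ errors and at most $\ps n$ erasures. With lookahead $k$, the symbol $y_i$ may also depend on $x_{i+1},\dots,x_{i+k}$. Running times refer to a RAM with words of $O(\log n)$ bits. We write $[k]=\{1,\dots,k\}$, and $\avg$ denotes a uniform average.

\paragraph{Components:}
We use two standard constructions.

\begin{theorem}[\cite{Spi}; see also \cite{GI}]\label{thm:outer}
For every $\beta>0$ there is $\gamma\in(0,1)$ such that, for all large $N$, one can construct in polynomial time a binary code of length $N$ and rate at least $1-\beta$ that is encoded, and decoded from $\gamma N$ errors, in deterministic time $O(N)$.\footnote{All large lengths are obtained by placing a bounded number of codewords side by side and padding, which changes $\gamma$ by a constant factor.}
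\end{theorem}

\begin{theorem}[Margulis--Gabber--Galil expanders; see {\cite[Theorem 8.2]{HLW}}]\label{thm:exp}
For every $m$ there are eight explicit affine permutations $\pi_1,\dots,\pi_8$ of $\ZZ_m^2$ such that the operator $f\mapsto\avg_i f\circ\pi_i$ has $\ell_2$-norm at most $5\sqrt2/8$ on functions of mean zero.
\end{theorem}

\paragraph{Parameters:}
For real $s$ and $e,z\ge0$ define
\[
G(s,e)=\begin{cases}s\,(1-H_q(e/s)),& e<\theta s,\\ 0,&\text{otherwise,}\end{cases}
\qquad\qquad c(e,z)=G(1-z,e).
\]
Thus $c(e,z)$ measures the information per symbol that survives a fraction $e$ of errors and a fraction $z$ of erasures. The function $G$ is continuous, and $C=\min_{e\in[0,p]}G(\alpha(e),e)$ because $e/\alpha(e)\le\theta/2$. We choose constants in the following order.
\begin{enumerate}[itemsep=0pt]
\item By uniform continuity, choose $\zeta\in(0,\theta)$ such that
\begin{equation}\label{eq:zeta}
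G(\alpha(e)-4\zeta/\theta,\,e)\ge C-\eps/4\qquad\text{for all }e\in[0,p+\zeta].
\end{equation}
\item Put $\eta=\frac12(1-H_q(\theta-\zeta/4))$ and $K=\ln(2/\eta)$. Take $\gamma$ from Theorem~\ref{thm:outer} with $\beta=\eps/8$.
\item Choose an integer $T\ge\max\{4(K+2)/\eps,\ 2\ln(4/\gamma)/\zeta\}$ and put $a=\lceil(C-\eps/2)T\rceil$. Then
\begin{equation}\label{eq:a}
a\ge1,\qquad a+K+1\le(C-\eps/4)T\le T.
\end{equation}
\item Choose $\delta\le\min\bigl\{\frac{\eps}{8},\frac{\eta}{2T^2},\frac{\gamma\zeta}{16(2T+13)}\bigr\}$ with $1/\delta$ a positive integer. Put $\lambda=\delta^3/12$.
\item Put $D=8^{k}$, where $k$ is even and $(5\sqrt2/8)^k\le\lambda$.
\item Let $\ell$ be a power of two that is sufficiently large in terms of all the above.
\end{enumerate}

\paragraph{Code structure:}
Let $\nu$ be the largest integer for which $n_0=T\ell D^T\nu^2$ is at most $(1-\delta/2)n$. For large $n$ we have $n\le(1+\delta)n_0$. Define sets of \emph{nodes}
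\[
V_{T+1}=[\nu^2],\qquad V_j=V_{j+1}\times\ZZ_D\quad(j\in[T]),
\]
and put $N_j=|V_j|$ and $\ell_j=\ell D^{j-1}$. Nodes in $V_j$ have \emph{level} $j$. Nodes of level $1$ are \emph{leaves}, and nodes of level $T+1$ are \emph{roots}.

Each $N_{j+1}$ is a square. The $k$-fold compositions of the maps in Theorem~\ref{thm:exp} therefore give permutations $\pi_{j,i}$ of $V_{j+1}$, indexed by $i\in\ZZ_D$, whose averaging operator $A_j$ has norm at most $\lambda$ on functions of mean zero.

\begin{definition}[Candidates]
Let $\cW_1=\cX^{a\ell}$ and $\cW_{j+1}=(\ZZ_D\times\cW_j)^{\ZZ_D}$. A \emph{candidate} of level $j$ is a pair $(u,w)\in V_j\times\cW_j$, and $w$ is its \emph{content}. If $(v,w)$ has level $j+1$ and $w=(g_i,w_i)_{i\in\ZZ_D}$, then its $i$-th \emph{child} is the level-$j$ candidate $\bigl((\pi_{j,i}(v),g_i),\,w_i\bigr)$.
\end{definition}

For $j\in[T]$ we fix a \emph{sub-code} $\cC_j:\cW_j\times[\ell]\to\cX^{\ell_j}$, whose second argument is called the \emph{secret}. The sub-codes are tables of constant size, supplied by Claim~\ref{cl:subcodes}.

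Finally, put $h=\min\{\nu^2,\lfloor r/(T\log_2(D\ell))\rfloor\}$. For large $n$ and $r_0$ we have $h\ge\lambda^{-2}$, and $h=\Omega(r)$ because $r\le n=O(\nu^2)$. For each $j\in[T]$, partition $V_{j+1}$ into $h$ \emph{classes}, each of size at most $2N_{j+1}/h$. A \emph{random class function} on $V_{j+1}$ is constant on each class and takes independent uniform values on different classes.

\paragraph{Encoder:}
The message consists of $\lfloor a\ell\log_2q\rfloor$ messages for the code of Theorem~\ref{thm:outer} with length $N_1$. Alice encodes each of them, indexing the coordinates by leaves. She stores the bits in coordinate $u$ as an element $w(u)\in\cW_1$, using a fixed injection. Then, for $j=1,\dots,T$, she performs two steps.

\smallskip
\noindent\textbf{Send.} She draws a random class function $s_j:V_{j+1}\to[\ell]$. For each $u=(v,g)\in V_j$ she transmits the \emph{piece} $\cC_j(w(u),s_j(v))$. These pieces form \emph{chunk} $j$, which has length $N_j\ell_j=n_0/T$.

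\smallskip
\noindent\textbf{Merge.} She draws a random class function $\sigma_j:V_{j+1}\to\ZZ_D$. For $v\in V_{j+1}$ she sets
\[
g_i(v)=i+\sigma_j(\pi_{j,i}(v)),\qquad u_i(v)=(\pi_{j,i}(v),g_i(v)),\qquad
w(v)=\bigl(g_i(v),w(u_i(v))\bigr)_{i\in\ZZ_D}.
\]

The other $n-n_0$ symbols are zeros in fixed positions, with at least $\lfloor\delta n/(2T)\rfloor$ of them after each chunk. Bob ignores these positions.

We call $(u,w(u))$ the \emph{true} candidate at $u$. The children of the true candidate at $v$ are the true candidates at the nodes $u_i(v)$. The map $(v,i)\mapsto u_i(v)$ is a bijection from $V_{j+1}\times\ZZ_D$ to $V_j$: from $u_i(v)=(v',g)$ one recovers $i=g-\sigma_j(v')$ and $v=\pi_{j,i}^{-1}(v')$.

\paragraph{Decoding process:}
For $y\in\cY^{\ell_j}$ and $w\in\cW_j$, let $z(y)$ be the fraction of erased positions of $y$, and let
\[
d(y,w)=\min_{s\in[\ell]}\frac1{\ell_j}\bigl|\{i:\ y_i\ne\Lambda,\ y_i\ne\cC_j(w,s)_i\}\bigr|.
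\]
When $y$ is the piece received for node $u$, we write $z(u)$ and $d(u,w)$. For a real $x$, let $x^{\uparrow}$ be the least multiple of $\delta$ that is at least $x+\delta$. Bob computes $z_j=(\avg_{u\in V_j}z(u))^{\uparrow}$. He cannot see the errors, so he tries all possible error levels.

\begin{definition}[Trajectories]
Let $\Gamma=\delta\ZZ\cap[0,2]$. A \emph{trajectory} is a vector $\be\in\Gamma^T$ with $\sum_je_j\le(p+3\delta)T$. Put $I_t(\be)=\sum_{j\le t}c(e_j,z_j)$. The \emph{decoding point} $t(\be)$ is the least $t$ with $I_t(\be)\ge a+K$. It exists by Claim~\ref{cl:energy}.
\end{definition}

\begin{definition}[Typical candidates]\label{def:typ}
Every candidate of level $1$ is \emph{$\be$-typical}. A candidate of level $j+1$ with children $(u_i,w_i)$ is $\be$-typical if
\[
\avg_i d(u_i,w_i)\le e_j,\qquad \avg_i z(u_i)\le z_j,
\]
and at most $\delta D$ of its $D$ children are not $\be$-typical. The \emph{list} $\cL_{\be}(u)$ is the set of $w$ for which $(u,w)$ is $\be$-typical.
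\end{definition}

\begin{definition}[Selections]
A \emph{selection} is a map $X:V_{T+1}\to\cW_{T+1}$. A \emph{path} of $X$ to level $j$ is specified by a root $v$ and indices $i_T,\dots,i_j\in\ZZ_D$. It starts at $(v,X(v))$ and passes to the children with these indices in turn. Given $\be$, define a function $F_X$ on all nodes as follows. If $u$ is not a root, $F_X(u)$ is the number of paths of $X$ that end at node $u$, minus one. If $v$ is a root, $F_X(v)$ is $0$ when $(v,X(v))$ is $\be$-typical and $1$ otherwise.
\end{definition}

There are exactly $N_j$ paths to level $j$. The indices and the end node of a path determine its starting node, so $|F_X|\le D^T$ everywhere. We use the inner product
\[
\langle F,F'\rangle=\sum_{j=1}^{T+1}\avg_{u\in V_j}F(u)F'(u).
\]
Then $\|F_X\|^2\le\Delta^2$, where $\Delta^2=(T+1)D^{2T}$. Put $J=\Delta^2/\delta^2$. Bob proceeds as follows, breaking ties in any fixed way.

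\smallskip
\noindent\textbf{1.} For each trajectory $\be$, compute selections $X_1,\dots,X_J$, where $X_{i+1}$ minimizes $\langle F_{X_1}+\dots+F_{X_i},F_X\rangle$ over all selections $X$. Say that $\be$ \emph{passes} if $\|\avg_{i\in[J]}F_{X_i}\|\le2\delta$.

\smallskip
\noindent\textbf{2.} Among the trajectories that pass, take one with the smallest decoding point. If none passes, declare failure.

\smallskip
\noindent\textbf{3.} For each leaf $u$, consider all paths of this trajectory's selections $X_1,\dots,X_J$ that end at $u$. Let $\hat w(u)$ be the most frequent content at their ends, or an arbitrary content if there are no such paths. Decode the outer codewords from $(\hat w(u))_{u\in V_1}$.

\paragraph{Adversarial behavior:}
For the analysis we fix the message and Calvin's coins. The only remaining randomness is the independent sequence
\begin{equation}\label{eq:order}
s_1,\sigma_1,s_2,\sigma_2,\dots,s_T,\sigma_T.
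\end{equation}
We use just one consequence of causality: \emph{the received chunks $1,\dots,j$ are determined by the terms of \eqref{eq:order} up to $s_j$}. Because of the zeros between chunks, this remains true with lookahead $\lfloor\delta n/(2T)\rfloor$.

Let $\rho(u)$ be the fraction of all positions of the piece of $u$ at which Calvin makes an error. The \emph{true trajectory} $\bt$ is given by $e^\circ_j=(\avg_{u\in V_j}\rho(u))^{\uparrow}$. Since $n\le(1+\delta)n_0$,
\begin{equation}\label{eq:budget}
\sum_je_j^\circ\le(p+3\delta)T,\qquad \sum_jz_j\le(\ps+3\delta)T.
\end{equation}
In particular $\bt$ is a trajectory.

\section{Code Analysis}\label{sec:analysis}

This section outlines the proof of Theorem~\ref{thm:main}. The details are in Appendix~\ref{app:ach}, and Table~\ref{tab} collects the notation.

\paragraph{Existence of the decoding point:}
The capacity formula enters only through Claim~\ref{cl:energy}. It shows that every trajectory satisfies the \emph{energy bounding condition}
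\begin{equation}\label{eq:energy}
\sum_{j>t}(2e_j+z_j)<\theta(T-t)-\zeta T\qquad\text{for all }0\le t\le t(\be).
\end{equation}
Claim~\ref{cl:listsize} shows that all lists above the decoding point are small, whatever word is received.

\paragraph{Existence of a passing trajectory:}
Each merge is independent of the noise that precedes it. Hence almost all true candidates are $\bt$-typical, and $\bt$ passes (Claims~\ref{cl:regular} and~\ref{cl:pass}). The trajectory $\be$ chosen by Bob therefore satisfies $t(\be)\le t(\bt)$.

\paragraph{Success of Bob's decoding:}
The lists of level $j$ are fixed before the secrets of chunk $j$ are drawn. So, for $j>t(\be)$, most transmitted pieces are at relative distance at least about $\theta$ from all pieces of all false typical candidates. Suppose a noticeable fraction of Bob's paths end in false contents. We show that $e_j+e^\circ_j+z_j$ must then be at least about $\theta$ on average over $j>t(\be)$. This contradicts \eqref{eq:energy} for $\be$ and $\bt$ (Claim~\ref{cl:sound}).

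\appendix

\section{Converse}\label{app:converse}

The proof has three steps. Claim~\ref{cl:plan} chooses the parameters of the attack. Claim~\ref{cl:wait} handles deterministic codes in which many messages share a prefix, and Claim~\ref{cl:guess} handles the other deterministic codes. Stochastic codes are then reduced to deterministic ones. The decoder may be randomized throughout.

Let $M_q(N,d)$ be the largest size of a $q$-ary code of length $N$ whose pairwise distances all exceed $d$. Put $R_q(\omega)=\limsup_N\frac1N\log_qM_q(N,\omega N)$.

\begin{theorem}[Plotkin and Elias--Bassalygo bounds \cite{vL}; linear programming bound \cite{MRRW,Aal}]\label{thm:classic}
If $\omega>\theta$, then $M_q(N,\omega N)\le\omega/(\omega-\theta)$. If $0<\omega<\theta$, then
\begin{align}
R_q(\omega)&\le1-H_q\bigl(\theta-\sqrt{\theta(\theta-\omega)}\bigr),\label{eq:EB}\\
R_q(\omega)&\le H_q\Bigl(\tfrac1q\bigl(\sqrt{(q-1)(1-\omega)}-\sqrt\omega\bigr)^2\Bigr).\label{eq:LP}
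\end{align}
\end{theorem}

The right side of \eqref{eq:EB} is continuous and strictly less than $1-H_q(\omega/2)$. At $\omega=\theta-\xi$ the argument of $H_q$ in \eqref{eq:LP} is $O(\xi^2)$, so $R_q(\theta-\xi)=o(\xi)$ as $\xi\downarrow0$.

\begin{claim}\label{cl:plan}
There are $0<\tau_1\le\tau_2<1$, $\rho\in[0,\theta)$ and $\omega>0$ such that
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $\theta(1-\tau_2)<2p+\ps$;
\item either $\rho\tau_1+(\tau_2-\tau_1)<p$, or both $\rho\tau_1\le p$ and $\tau_2-\tau_1<\ps$;
\item $\omega(1-\tau_2)<2(p-\rho\tau_1)+\ps-2(\tau_2-\tau_1)$;
\item $\tau_1(1-H_q(\rho))+(1-\tau_2)R_q(\omega)<C$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\pb$ attain the minimum in \eqref{eq:C}. Put $\alpha=\alpha(\pb)$ and $\rho=\pb/\alpha\le\theta/2$. Then $C=\alpha(1-H_q(\rho))$ and $\theta(1-\alpha)=2(p-\pb)+\ps$.

Suppose $\alpha<1$. For small $\xi>0$ take
\[
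\tau_1=\alpha-\xi,\qquad\tau_2=\alpha+\xi,\qquad\omega=\theta-\frac{4\xi}{1-\alpha}.
\]
Condition (i) holds because $\tau_2>\alpha$. Condition (ii) holds because $\rho\tau_1\le\pb$ and at least one of $p-\pb$ and $\ps$ is positive. Condition (iii) follows from $\omega(1-\tau_2)<\omega(1-\alpha)=2(p-\pb)+\ps-4\xi$. The left side of (iv) is $C-\xi(1-H_q(\rho))+o(\xi)$, which is less than $C$.

Suppose $\alpha=1$. Then $\ps=0$, $\rho=p>0$ and $C=1-H_q(p)$. Take $\tau_1=\tau_2<1$ close enough to $1$ that (i) holds. By \eqref{eq:EB} there is $\omega\in(0,2p)$ with $R_q(\omega)<1-H_q(p)$. Conditions (ii)--(iv) follow.
\end{proof}

Let $2\eps_0$ be the difference between the two sides of (iv). Fix a deterministic code $m\mapsto\mathbf x(m)$ of rate at least $C-\eps_0$, and let the message be uniform. Put $E=\lfloor pn\rfloor$, $Z=\lfloor\ps n\rfloor$ and $b_i=\lfloor\tau_in\rfloor$. The \emph{prefix} of a word consists of its first $b_2$ symbols, and the \emph{suffix} is the rest.

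Call two distinct messages \emph{close} if their suffixes are at distance at most $2E+Z$. By (i) and the Plotkin bound, there is a constant $L$ such that, for large $n$, any $L+1$ messages contain a close pair. Partition the messages into \emph{cells} according to the prefixes of their codewords. Let $\beta$ be the fraction of messages that lie in cells of size at least $2L$.

\begin{claim}[Wait and push]\label{cl:wait}
Some causal adversary forces average error probability at least $\beta/(4L)$.
\end{claim}

\begin{proof}
Calvin leaves the prefix intact. This tells him the cell of the message $m$, and he picks $m'$ uniformly from that cell. He then acts only at positions where the transmitted symbol differs from that of $\mathbf x(m')$. He erases the first $Z$ of them. At the others he outputs alternately the transmitted symbol and the symbol of $\mathbf x(m')$, with a fair coin deciding which comes first. He omits any error that would exceed his budget.

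If $m$ and $m'$ are close, no error is omitted, and the distribution of the received word is unchanged when $m$ and $m'$ are interchanged. The pairs $(m,m')$ and $(m',m)$ are equally likely. Hence Bob errs with probability at least $\frac12\PP[m,m'\text{ are close}]$.

On a cell of size $N\ge2L$, the graph of close pairs has independence number at most $L$. By Tur\'an's theorem its average degree is at least $N/L-1\ge N/(2L)$. So $m$ and $m'$ are close with probability at least $\beta/(2L)$.
\end{proof}

\begin{claim}[Babble, wipe and guess]\label{cl:guess}
Some causal adversary forces average error probability at least $(1-\beta-o(1))/(4L)$.
\end{claim}

\begin{proof}
Calvin adds to the first $b_1$ symbols a uniformly random vector of weight $k=\lfloor\rho b_1\rfloor$. He overwrites the next $b_2-b_1$ symbols with zeros if the first alternative of (ii) holds, and erases them otherwise. Charge him for this whole window. By (ii) and (iii), for large $n$ he is left with fixed budgets of $E'\ge0$ errors and $Z'\ge0$ erasures, where $2E'+Z'\ge\omega(n-b_2)$.

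Let $y$ be the received prefix. Call the pair $(m,y)$ \emph{safe} if Bob outputs $m$ with probability greater than $1/2$ whenever $y$ is followed by the suffix of $\mathbf x(m)$ with at most $E'$ errors and $Z'$ erasures. Two suffixes within distance $2E'+Z'$ have a common corruption of this kind. So each $y$ belongs to at most $M_q(n-b_2,\omega(n-b_2))$ safe pairs. There are at most $q^{b_1}$ values of $y$. Therefore
\[
\PP[(m,y)\text{ is safe}]\le\frac{q^{b_1}\,M_q(n-b_2,\omega(n-b_2))}{|\cU|\binom{b_1}{k}(q-1)^k}\le q^{-\eps_0n+o(n)},
\]
by (iv) and the choice of $\eps_0$.

After the prefix, Calvin picks $m'$ uniformly from the cell of $m$. If $(m',y)$ is not safe, he applies to the suffix a pattern of additive errors and erasures that witnesses this. The pattern respects his budget even when $m'\ne m$. With probability at least $1-\beta-o(1)$, the cell has fewer than $2L$ messages and $(m,y)$ is not safe. Given this, $m'=m$ with probability at least $1/(2L)$, and Bob then errs with probability at least $1/2$.
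\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Against a deterministic code, one of the two attacks forces error at least $\kappa_0=1/(9L)$ for large $n$. Given a stochastic code, let $\mathbf x(m)$ be a most likely codeword of $m$. Alice sends it with probability at least $\max\{2^{-r},q^{-n}\}$. Calvin attacks the deterministic code $m\mapsto\mathbf x(m)$ with the same decoder, and stops interfering if the prefix belongs to no cell. This gives the stated bound. By averaging, his coins can also be fixed.
\end{proof}

\section{Achievability}\label{app:ach}

The statements of this appendix are arranged as follows.
\begin{enumerate}[label=\textbf{\arabic*}.,itemsep=0pt]
\item Lemmas~\ref{le:G}--\ref{le:greedy} concern the function $G$, a single merge, and the greedy procedure.
\item Claim~\ref{cl:energy} proves the energy bounding condition.
\item Claims~\ref{cl:subcodes} and \ref{cl:listsize} choose the sub-codes and bound the list sizes.
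\item Claims~\ref{cl:regular} and \ref{cl:pass} show that the true trajectory passes with high probability.
\item Claim~\ref{cl:sound} shows that Bob then recovers almost all leaves.
\end{enumerate}

\subsection{Preliminaries}

\begin{lemma}\label{le:G}
The function $G$ is convex and positively homogeneous. It is nondecreasing in $s$ and nonincreasing in $e$. The function $c$ is convex, is nonincreasing in both arguments, and takes values in $[0,1]$. If $y\in\cY^N$ has $zN$ erasures, then a uniform word in $\cX^N$ differs from $y$ in at most $eN$ unerased positions with probability at most $q^{-Nc(e,z)}$.
\end{lemma}

\begin{proof}
The tangents to the convex function $1-H_q(x)$ at points of $(0,\theta]$ have the form $A-Bx$ with $A,B\ge0$, and the tangent at $\theta$ is zero. The value $G(s,e)$ is the supremum of $As-Be$ over these tangents. This gives the assertions about $G$ and $c$. The last assertion is the usual bound $q^{N'H_q(x)}$ on the volume of a ball of relative radius $x\le\theta$ in $\cX^{N'}$, with $N'=(1-z)N$.
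\end{proof}

Suppose that a quantity depends on a random class function, and that changing the value on a class of density $\mu$ changes the quantity by at most $\mu$. The densities satisfy $\sum\mu^2\le2/h$. McDiarmid's bounded differences inequality therefore gives, for $x>0$,
\begin{equation}\label{eq:mcd}
\PP[\text{the quantity exceeds its mean by more than }x]\le\exp(-x^2h).
\end{equation}
For $f:V_j\to[0,1]$ and $v\in V_{j+1}$, put $\dev_f(v)=|\avg_if(u_i(v))-\avg f|$.

\begin{lemma}\label{le:merge}
For each fixed $f:V_j\to[0,1]$, we have $\avg_v\dev_f(v)\le2\lambda$ with probability at least $1-\exp(-\lambda^2h)$ over $\sigma_j$.
\end{lemma}

\begin{proof}
Put $\bar f(v)=\avg_gf(v,g)$ and $Y(v)=\avg_if(u_i(v))$. Then $\EE Y(v)=A_j\bar f(v)$. Since $\bar f$ has variance at most $1/4$,
\[
\avg_v(\EE Y(v)-\avg f)^2\le\lambda^2/4.
\]
Group the indices $i$ according to the class $P$ that contains $\pi_{j,i}(v)$. This writes $Y(v)$ as a sum of independent terms, where the term for $P$ lies in $[0,A_j\one_P(v)]$. If $\mu_P$ is the density of $P$, then
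\[
\avg_v\operatorname{Var}Y(v)\le\frac14\sum_P\avg_v(A_j\one_P(v))^2
\le\frac14\sum_P(\mu_P^2+\lambda^2\mu_P)\le\frac14\Bigl(\frac2h+\lambda^2\Bigr)\le\frac{3\lambda^2}4.
\]
Thus $\EE\avg_v\dev_f(v)^2\le\lambda^2$, and so $\EE\avg_v\dev_f(v)\le\lambda$. Changing $\sigma_j$ on $P$ affects $u_i(v)$ for at most a fraction $\mu_P$ of the pairs $(v,i)$. Now apply \eqref{eq:mcd} with $x=\lambda$.
\end{proof}

\begin{lemma}\label{le:greedy}
Fix a trajectory $\be$. If some selection $X$ has $\|F_X\|\le\delta$, then $\be$ passes.
\end{lemma}

\begin{proof}
Put $S_i=F_{X_1}+\dots+F_{X_i}$, with $S_0=0$. The choice of $X_{i+1}$ gives $\langle S_i,F_{X_{i+1}}\rangle\le\langle S_i,F_X\rangle\le\delta\|S_i\|$. We show by induction that $\|S_i\|\le\delta i+\Delta\sqrt i$. Indeed,
\begin{align*}
\|S_{i+1}\|^2&\le\|S_i\|^2+2\delta\|S_i\|+\Delta^2\\
&\le\delta^2(i^2+2i)+2\delta\Delta(i+1)\sqrt i+\Delta^2(i+1)
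\le\bigl(\delta(i+1)+\Delta\sqrt{i+1}\bigr)^2.
\end{align*}
Hence $\|S_J\|/J\le\delta+\Delta/\sqrt J=2\delta$.
\end{proof}

\subsection{The energy bounding property}

\begin{claim}\label{cl:energy}
For every trajectory $\be$, the decoding point exists and \eqref{eq:energy} holds.
\end{claim}

\begin{proof}
Suppose that the inequality in \eqref{eq:energy} fails for some $t\in\{0,\dots,T\}$. Put $\tau=t/T$, $e=\frac1T\sum_{j\le t}e_j$ and $z=\frac1T\sum_{j\le t}z_j$. Since $3\delta\le\zeta$, the definition of a trajectory and \eqref{eq:budget} give $e\le p+\zeta$ and
\[
2(p+\zeta-e)+(\ps+\zeta-z)\ge\theta(1-\tau)-\zeta.
\]
Hence $\tau-z\ge\tau-z/\theta\ge\alpha(e)-4\zeta/\theta$. By Lemma~\ref{le:G}, \eqref{eq:zeta} and \eqref{eq:a},
\[
I_t(\be)\ge T\,G(\tau-z,e)\ge(C-\eps/4)T\ge a+K+1.
\]
The inequality in \eqref{eq:energy} does fail at $t=T$, so $t(\be)$ exists. Each term of $I_t$ is at most $1$, so $I_t(\be)<a+K+1$ for $t\le t(\be)$. The inequality therefore cannot fail at any such $t$.
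\end{proof}

\subsection{List decoding properties}

In this subsection, asymptotic notation refers to $\ell\to\infty$ with the earlier constants fixed. By induction on $j$, we have $|\cW_j|=O(q^{a\ell_j})$.

By Definition~\ref{def:typ}, the list at a node $v$ of level $j+1$ is determined by $\cC_j$ and the following data: the pair $(e_j,z_j)$, and the lists and received pieces at the nodes $(\pi_{j,i}(v),g)$ for $i,g\in\ZZ_D$. Let $\cF_1=\{\cW_1\}$. Let $\cF_{j+1}$ be the family of subsets of $\cW_{j+1}$ that this rule produces from any pair in $\Gamma^2$, any $D^2$ members of $\cF_j$, and any $D^2$ words in $\cY^{\ell_j}$.

Every list of level $j$ belongs to $\cF_j$. The family $\cF_j$ depends on $\cC_1,\dots,\cC_{j-1}$, but not on $\cC_j$ or $n$. Moreover,
\[
|\cF_{j+1}|\le|\Gamma|^2\bigl(|\cF_j|(q+1)^{\ell_j}\bigr)^{D^2},
\]
so $|\cF_j|=2^{O(\ell)}$ uniformly over all choices of sub-codes.

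For $\cL\subseteq\cW_j$ and $w\in\cW_j$, call a secret $s$ \emph{bad for $(\cL,w)$} if $\cC_j(w,s)$ is within distance $(\theta-\zeta/4)\ell_j$ of $\cC_j(w',s')$ for some $w'\in\cL\setminus\{w\}$ and some $s'\in[\ell]$.

\begin{claim}\label{cl:subcodes}
For all large $\ell$ there are sub-codes with the following properties, for every $j\in[T]$ and $\cL\in\cF_j$.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item For all $y\in\cY^{\ell_j}$ and $x\in\{0,1/\ell_j,\dots,1\}$,
\[
|\{w\in\cL:d(y,w)\le x\}|\le\ell^2\max\bigl\{1,\ |\cL|\,q^{-\ell_jc(x,z(y))}\bigr\}.
\]
\item If $|\cL|\le q^{\eta\ell_j}$, then for each $w\in\cW_j$ at most $\delta\ell$ secrets are bad for $(\cL,w)$.
\end{enumerate}
\end{claim}

\begin{proof}
Suppose $\cC_1,\dots,\cC_{j-1}$ are fixed. Choose the entries of $\cC_j$ independently and uniformly.

The count in (a) is a sum of independent indicators. By Lemma~\ref{le:G} its mean is at most $\ell|\cL|q^{-\ell_jc(x,z(y))}$. The claimed bound $B$ is at least six times this mean, and $B\ge\ell^2$. By Chernoff's bound it is exceeded with probability at most $2^{-B}\le2^{-\ell^2}$.

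For (b), condition on all entries $\cC_j(w',s')$ with $w'\ne w$. The secrets are then bad independently, each with probability at most $\ell|\cL|q^{-2\eta\ell_j}\le\ell q^{-\eta\ell_j}$. More than $\delta\ell$ of them are bad with probability at most $2^\ell(\ell q^{-\eta\ell_j})^{\delta\ell}=2^{-\Omega(\ell^2)}$.

There are $2^{O(\ell)}$ choices of $(\cL,y,x,w)$, so a union bound shows that a suitable $\cC_j$ exists.
\end{proof}

Let $\psi(x)=x$ for $x\ge1$ and $\psi(x)=\exp(x-1)$ for $x\le1$. This function is increasing and convex, and $\psi'=\min\{1,\psi\}$.

\begin{claim}\label{cl:listsize}
For large $\ell$, every trajectory $\be$, every $j\in[T]$ and every $u\in V_j$,
\begin{equation}\label{eq:listsize}
\frac1{\ell_j}\log_q|\cL_{\be}(u)|\le\psi\bigl(a-I_{j-1}(\be)\bigr)+(j-1)T\delta.
\end{equation}
In particular, $|\cL_{\be}(u)|\le q^{\eta\ell_j}$ whenever $j>t(\be)$.
\end{claim}

\begin{proof}
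For $j=1$ both sides of \eqref{eq:listsize} equal $a$. Assume the bound at level $j$. Write $\psi_j=\psi(a-I_{j-1}(\be))$, $\mu=\min\{1,\psi_j\}$ and $b=\psi_j+(j-1)T\delta$.

We count the typical contents $(g_i,w_i)_i$ at a node of level $j+1$. First fix the values $g_i$, which determine the nodes $u_i$ of the children. Also fix the distances $x_i=d(u_i,w_i)$ and the set of at most $\delta D$ indices whose children are atypical. There are $\ell^{O(1)}$ ways to make these choices. Put $c_i=c(x_i,z(u_i))$. Typicality and Lemma~\ref{le:G} give $\avg_ic_i\ge c(e_j,z_j)$.

Since $0\le c_i\le1$, we have $\max\{0,b-c_i\}\le b-\mu c_i$. By Claim~\ref{cl:subcodes}(a), a typical child therefore has at most $\ell^2q^{\ell_j(b-\mu c_i)}$ possible contents. An atypical child has at most $|\cW_j|\le O(1)\,q^{\ell_j(a+b-\mu c_i)}$ possible contents. Multiplying over $i$ and using $\ell_{j+1}=D\ell_j$, we find that the list has size at most
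\[
\ell^{O(1)}\,q^{\ell_{j+1}(b-\mu c(e_j,z_j)+a\delta)}.
\]
The factor $\ell^{O(1)}$ is at most $q^{\delta\ell_{j+1}}$ for large $\ell$, and $a+1\le T$. Convexity of $\psi$ gives $\psi_j-\mu c(e_j,z_j)\le\psi(a-I_j(\be))$. This proves \eqref{eq:listsize} at level $j+1$.

If $j>t(\be)$, the right side of \eqref{eq:listsize} is at most $\psi(-K)+T^2\delta\le\eta$.
\end{proof}

\subsection{Establishing the existence of a passing trajectory}

For $j\in[T]$, call $u\in V_j$ \emph{exposed for $\be$} if $|\cL_{\be}(u)|\le q^{\eta\ell_j}$ and the secret used at $u$ is bad for $(\cL_{\be}(u),w(u))$. For $j\in[T+1]$ and $u\in V_j$, let $\chi_j(u)$ be $1$ if the true candidate at $u$ is not $\bt$-typical, and $0$ otherwise.

\begin{definition}
The transmission is \emph{regular} if the following hold for every $j\in[T]$.
\begin{enumerate}[label=(R\arabic*),itemsep=0pt,leftmargin=3em]
\item $\avg_v\dev_f(v)\le2\lambda$ for each of the three functions $f=\rho,z,\chi_j$ on $V_j$.
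\item For every trajectory $\be$, at most a fraction $2\delta$ of $V_j$ is exposed for $\be$.
\end{enumerate}
\end{definition}

\begin{claim}\label{cl:regular}
The transmission is regular with probability at least $1-T(3+|\Gamma|^T)\exp(-\lambda^2h)$.
\end{claim}

\begin{proof}
Typicality at level $j$ involves only the received chunks and the trajectory coordinates with index less than $j$. The true contents of level $j$ involve only $\sigma_1,\dots,\sigma_{j-1}$. Hence the three functions in (R1) are determined by the terms of \eqref{eq:order} that precede $\sigma_j$. Condition on these terms and apply Lemma~\ref{le:merge}.

For (R2), fix $\be$ and condition on the terms that precede $s_j$. This fixes $\cL_{\be}(u)$ and $w(u)$ for all $u\in V_j$. By Claim~\ref{cl:subcodes}(b), each node is exposed with probability at most $\delta$. By \eqref{eq:mcd}, the exposed fraction exceeds $2\delta$ with probability at most $\exp(-\delta^2h)\le\exp(-\lambda^2h)$. A union bound completes the proof.
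\end{proof}

\begin{claim}\label{cl:pass}
If (R1) holds at every level, then $\avg\chi_j\le\delta^2$ for all $j\in[T+1]$, and $\bt$ passes.
\end{claim}

\begin{proof}
We have $\chi_1=0$. Suppose $\avg\chi_j\le\delta^2$, which is at most $\delta/2$. Note that $d(u,w(u))\le\rho(u)$. So the true candidate at $v\in V_{j+1}$ is $\bt$-typical whenever all three deviations at $v$ are at most $\delta/2$. By (R1) and Markov's inequality, $\avg\chi_{j+1}\le3\cdot4\lambda/\delta=\delta^2$.

Now let $X(v)=w(v)$ for every root $v$. Each merge is a bijection, so exactly one path of $X$ ends at each node. Hence $\|F_X\|^2=\avg\chi_{T+1}\le\delta^2$, and Lemma~\ref{le:greedy} applies.
\end{proof}

\subsection{Utilizing the energy bounding condition}

\begin{claim}\label{cl:sound}
Suppose that the transmission is regular, that $\be$ passes, and that $t(\be)\le t(\bt)$. Then Step~3, applied to $\be$, gives $\hat w(u)=w(u)$ for all but at most $\gamma N_1$ leaves.
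\end{claim}

\begin{proof}
The transmission is fixed in this proof, and ``typical'' means $\be$-typical. Choose one of $X_1,\dots,X_J$ uniformly, start at a uniform root, and repeatedly pass to a uniform child. This gives random candidates $(U_{T+1},W_{T+1}),\dots,(U_1,W_1)$. All probabilities below refer to this path.

\medskip\noindent\emph{Consequences of passing.}
Let $\bar F=\avg_iF_{X_i}$, so that $\|\bar F\|\le2\delta$. The root $U_{T+1}$ is uniform, and $\PP[U_j=u]=(1+\bar F(u))/N_j$ for $j\le T$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:unif}
|\EE f(U_j)-\avg f|\le2\delta\qquad\text{for all }j\in[T+1]\text{ and }f:V_j\to[0,1].
\end{equation}
The first candidate is atypical with probability $\avg_{v\in V_{T+1}}\bar F(v)\le2\delta$. A step from a typical candidate leads to an atypical one with probability at most $\delta$. Therefore
\begin{equation}\label{eq:atyp}
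\PP[\text{some candidate on the path is atypical}]\le(T+2)\delta.
\end{equation}

Let $B_j$ be the event that $W_j\ne w(U_j)$, and put $\beta_j=\PP[B_j]$. Children of a true candidate are true. Hence $B_j\subseteq B_{j+1}$, and $\beta_1\le\dots\le\beta_{T+1}\le1$. We will show that $\beta_1<\gamma/4$.

\medskip\noindent\emph{An inequality for one level.}
Put $t=t(\be)$, fix $t<j\le T$, and let
\[
Y=d(U_j,W_j)+z(U_j)+\rho(U_j).
\]
Compare the piece sent at $U_j$ with a piece of $W_j$ that attains $d(U_j,W_j)$. Wherever they differ, the received symbol is erased or differs from at least one of them. Their relative distance is therefore at most $Y$.

By Claim~\ref{cl:listsize}, all lists of level $j$ have size at most $q^{\eta\ell_j}$. So $Y\ge\theta-\zeta/4$ whenever $B_j$ occurs, $(U_j,W_j)$ is typical, and $U_j$ is not exposed. By (R2) and \eqref{eq:unif}, $U_j$ is exposed with probability at most $4\delta$. Together with \eqref{eq:atyp}, this gives
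\begin{equation}\label{eq:low}
\EE[Y\one_{B_{j+1}}]\ge(\theta-\zeta/4)\beta_j-(T+6)\delta.
\end{equation}

For an upper bound, condition on $(U_{j+1},W_{j+1})$, which determines whether $B_{j+1}$ occurs. If this candidate is typical, the conditional mean of $d(U_j,W_j)+z(U_j)$ is at most $e_j+z_j$. In any case it is at most $1$. Thus
\begin{equation}\label{eq:up1}
\EE[(d(U_j,W_j)+z(U_j))\one_{B_{j+1}}]\le\beta_{j+1}(e_j+z_j)+(T+2)\delta.
\end{equation}
To bound the remaining term we pass to the complement of $B_{j+1}$. Let $\bar\rho=\avg_{u\in V_j}\rho(u)$. If $B_{j+1}$ does not occur, then $U_j=u_i(U_{j+1})$ for a uniform $i$. By (R1) and \eqref{eq:unif} at level $j+1$,
\[
\EE[\rho(U_j)(1-\one_{B_{j+1}})]\ge(1-\beta_{j+1})\bar\rho-\EE\dev_\rho(U_{j+1})\ge(1-\beta_{j+1})\bar\rho-2\lambda-2\delta.
\]
Also $\EE\rho(U_j)\le\bar\rho+2\delta$ by \eqref{eq:unif}. Subtracting, and using $2\lambda\le\delta$ and $\bar\rho\le e_j^\circ$, we get
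\begin{equation}\label{eq:up2}
\EE[\rho(U_j)\one_{B_{j+1}}]\le\beta_{j+1}e_j^\circ+5\delta.
\end{equation}
Combining \eqref{eq:low}, \eqref{eq:up1} and \eqref{eq:up2} yields
\begin{equation}\label{eq:level}
\beta_{j+1}(e_j+e_j^\circ+z_j)\ge(\theta-\zeta/4)\beta_j-(2T+13)\delta.
\end{equation}

\medskip\noindent\emph{Summing over the levels.}
Suppose $\beta_1\ge\gamma/4$. Then $(2T+13)\delta/\beta_{j+1}\le\zeta/4$ by the choice of $\delta$. Divide \eqref{eq:level} by $\beta_{j+1}$, and use $1-x\le\ln(1/x)$ with $x=\beta_j/\beta_{j+1}\le1$. The result is
\[
e_j+e_j^\circ+z_j\ge\theta-\frac\zeta2-\ln\frac{\beta_{j+1}}{\beta_j}.
\]
The logarithms telescope, so
\[
\sum_{j>t}(e_j+e_j^\circ+z_j)\ge\theta(T-t)-\frac{\zeta T}2-\ln\frac4\gamma\ge\theta(T-t)-\zeta T.
\]
But $t=t(\be)\le t(\bt)$, so \eqref{eq:energy} holds at $t$ for both $\be$ and $\bt$. The average of these two strict inequalities contradicts the last display. Hence $\beta_1<\gamma/4$.

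\medskip\noindent\emph{The vote.}
If $\hat w(u)\ne w(u)$, then at least half of the paths that end at $u$ carry a false content. Thus $\PP[\hat w(U_1)\ne w(U_1)]\le2\beta_1$. By \eqref{eq:unif}, the fraction of such leaves is at most $2\beta_1+2\delta\le\gamma$.
\end{proof}

\subsection{Summary}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Error probability.} Suppose the transmission is regular. By Claim~\ref{cl:pass}, $\bt$ passes, so Step~2 selects a passing trajectory $\be$ with $t(\be)\le t(\bt)$. By Claim~\ref{cl:sound}, each outer codeword is recovered with at most $\gamma N_1$ errors, and Bob decodes correctly. Since $h=\Omega(r)$, Claim~\ref{cl:regular} bounds the error probability by $2^{-\kappa r}$ for $r\ge r_0$, with suitable $r_0$ and $\kappa$. Taking $\kappa<\delta/(2T)$ also covers lookahead $\kappa n$.

\emph{Rate and randomness.} For large $\ell$ and $n$, the rate is at least
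\[
\frac{(a\ell-1)(1-\eps/8)N_1}{(1+\delta)T\ell N_1}\ge\frac aT\Bigl(1-\frac\eps8\Bigr)^3\ge C-\eps.
\]
As $D$ and $\ell$ are powers of two, Alice uses exactly $Th\log_2(D\ell)\le r$ random bits.

\emph{Construction.} The conditions of Claim~\ref{cl:subcodes} are finite and do not involve $n$. Exhaustive search finds the sub-codes in constant time. The other components come from Theorems~\ref{thm:outer} and~\ref{thm:exp}.

\emph{Running time.} There are $O(1)$ outer codewords, each encoded and decoded in time $O(n)$. Apart from this, Alice spends constant time on each of $O(n)$ nodes. Bob tries $O(1)$ trajectories and computes $J=O(1)$ selections for each. Up to a term independent of $X$, the objective in Step~1 is a sum over roots $v$ of terms that depend only on $X(v)$. So he minimizes separately at each root. A root has $|\cW_{T+1}|=O(1)$ candidates, and each has $O(1)$ descendants. Hence its typicality and its contribution to the objective are computed in constant time. After scaling the inner product by $N_1$, these contributions are bounded integers. The norm test and the vote also take time $O(n)$.
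\end{proof}

\section{List Decoding}\label{app:list}

For Theorem~\ref{thm:list} we replace the outer code by a list-recoverable one. The following recent result is used only in this appendix.

\begin{theorem}[Jeronimo \cite{Jer}]\label{thm:LR}
Fix $0<R<R'\le1$ and $L\ge1$. There is an explicit infinite family of codes of rate at least $R$, over an alphabet of size $Q\le(L+1)^{O(1)}$ with exponent depending only on $R$ and $R'$, that has the following property. Given a set of at most $L$ symbols for each coordinate, only $O(1)$ codewords have their symbol in the given set on at least a fraction $R'$ of the coordinates. Constructing the code, encoding, and finding these codewords take deterministic near-linear time.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
\emph{The code.} Put $\eta=\eps/32$ and $K=\ln(2/\eta)$. Choose $T\ge4(K+2)/\eps$ with $\exp(-\eps T/16)\le\eps/32$, and put $a=\lceil(\Cl-\eps/2)T\rceil$. Choose $\delta$, the reciprocal of an integer, such that
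\[
\delta\le\frac{\eta}{2T^2},\qquad(T+1)\delta\le\frac\eps{32},\qquad c(p+3\delta,\ps+3\delta)\ge\Cl-\frac\eps8.
\]
Choose $\lambda$, $D$ and $\ell$ as in Section~\ref{sec:model}. Of the sub-codes we require only Claim~\ref{cl:subcodes}(a).

Apply Theorem~\ref{thm:LR} with $R=1-\eps/8$, $R'=1-\eps/12$ and $L=D^T\ell^2$. For a large length $N$ in the family, take the least $\nu$ with $N_1\ge N$. Then $N_1=(1+o(1))N$, and we pad the outer codewords to length $N_1$. Each leaf stores one symbol from each of $\lfloor a\ell/\log_qQ\rfloor$ outer codewords. Alice sends and merges as before, with $n=n_0$. Since $\log Q=O(\log\ell)$, the rate is at least $\Cl-\eps$ for large $\ell$ and $N$.

By convexity and \eqref{eq:budget}, every trajectory has $I_T(\be)\ge(\Cl-\eps/8)T$. Also $a+K+1\le(\Cl-\eps/4)T$. So $t(\be)$ exists, Claim~\ref{cl:listsize} holds with the same proof, and
\begin{equation}\label{eq:spare}
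\sum_{j>t(\be)}c(e_j,z_j)\ge\eps T/8.
\end{equation}

\emph{The decoder.} Fix $\be$. Call a candidate $(u,w)$ \emph{sharp} if its level lies in $(t(\be),T]$, it is $\be$-typical, and $c(d(u,w),z(u))\ge\eta$. Each node has at most $\ell^2$ sharp candidates. This follows from Claim~\ref{cl:listsize} and Claim~\ref{cl:subcodes}(a), applied with the largest admissible $x$ for which $c(x,z(u))\ge\eta$.

At each leaf, Bob collects the contents of all descendants of sharp candidates that lie at this leaf. A leaf and a sequence of indices determine the starting node of a path. So each leaf receives at most $\sum_{j\le T}D^{j-1}\ell^2\le L$ contents. This takes time $O(n)$. Bob list recovers each of the $O(1)$ outer codewords and outputs all combinations of the results. He does this for every trajectory. The output has size $O(1)$, and the total time is near-linear.

\emph{Correctness.} As in Claim~\ref{cl:regular}, (R1) holds at every level except with probability $3T\exp(-\lambda^2h)\le2^{-\kappa r}$. Assume that it holds, and take $\be=\bt$. Follow a uniform path of true candidates from a root to a leaf. Its end node is uniform. By Claim~\ref{cl:pass}, the path contains an atypical candidate with probability at most $\delta^2+T\delta\le\eps/32$.

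Over the children of a typical candidate of level $j+1$, the average of $c(d(u,w),z(u))$ is at least $c(e_j,z_j)$. So this quantity is less than $\eta$ for at most a fraction $1-c(e_j,z_j)+\eta$ of the children. By \eqref{eq:spare}, the probability that the whole path is typical but contains no sharp candidate is at most
\[
\prod_{j>t(\be)}\bigl(1-c(e_j,z_j)+\eta\bigr)\le\exp(-\eps T/8+\eta T)\le\eps/32.
\]
Hence all but at most $\eps N_1/16\le\eps N/12$ leaves receive their true content, and the transmitted message is in Bob's output.
\end{proof}

\section{Discussion of Special Cases}\label{app:special}

\subsection{Bit-Flip Channel}
Let $q=2$, $\ps=0$ and $0<p<1/4$. The function minimized in \eqref{eq:C} is convex, and its derivative at $\pb=p$ is $\log_2(16p(1-p)^3)$. So $C=1-H_2(p)$ for all $p\le0.08$. In this range Theorem~\ref{thm:main} gives linear-time unique decoding at the capacity of the binary symmetric channel, against every online adversary. Theorem~\ref{thm:converse} shows that deterministic codes fall short of this rate, however small $p$ is.

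\subsection{Erasure Channel}
Let $p=0$ and $0<\ps<\theta$, so that $C=1-\ps/\theta$. Theorem~\ref{thm:main} extends the polynomial-time binary codes of \cite{LKJLS} to linear time and to every alphabet. For $q=2$, Theorem~\ref{thm:converse} says that deterministic codes cannot approach rate $1-2\ps$, which is the case asked about in \cite{DJLS16}.

\begin{table}[htbp]
\centering
\caption{Table of Parameters}\label{tab}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|l|c|}\hline
symbol & description & value or definition\\\hline
$\theta$ & Plotkin threshold & $1-1/q$\\
$\zeta$ & slack in the energy bounding condition & \eqref{eq:zeta}\\
$\eta$ & list-size exponent above the decoding point & $\frac12(1-H_q(\theta-\zeta/4))$\\
$\gamma$ & error fraction corrected by the outer code & Theorem~\ref{thm:outer}\\
$T$ & number of chunks & constant\\
$a/T$ & rate before outer coding and padding & $\lceil(C-\eps/2)T\rceil/T$\\
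$\delta$, $\lambda$ & quantization step, expansion & $\lambda=\delta^3/12$\\
$D$ & number of groups merged at a time & constant\\
$\ell_j$ & length of a piece in chunk $j$ & $\ell D^{j-1}$\\
$h$ & number of classes per level & $\Theta(r)$\\
$\bt$ & true trajectory & Section~\ref{sec:model}\\
$t(\be)$ & decoding point & $\min\{t:I_t(\be)\ge a+K\}$\\
$J$ & number of greedy passes & $(T+1)D^{2T}/\delta^2$\\\hline
\end{tabular}
\end{table}

\end{document}
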